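\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cInd}{c-Ind}
\newcommand\F{\mathbb F}
\newcommand\aFq{\overline{\mathbb F}_q}
\newcommand\cO{\mathcal O}
\newcommand\cB{\mathcal B}
\newcommand\cS{\mathcal S}
\newcommand\A{\mathbb A}
\newcommand\J{\mathbb J}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Gm{\mathbb G_m}
\newcommand\tW{\tilde W}
\newcommand\vp{\varpi}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

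\begin{document}
\title{On the Structure of Minuscule Affine Deligne-Lusztig Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the affine Deligne-Lusztig variety $X_\mu(b)$ at hyperspecial level for every unramified group, every minuscule $\mu$ and every $b$.
After perfection, it is the image, under an equivariant bijective morphism, of a disjoint union of affine space bundles over classical Deligne-Lusztig varieties.
The orbits of pieces are indexed by the Weyl conjugates of $\mu$ whose convex hull is the Newton point of $b$, and each base, rank and stabilizer is explicit.
The decomposition is obtained by deforming the Ekedahl-Oort stratification until it refines the Newton stratification.
In particular, this describes the supersingular loci of the Siegel modular varieties of every genus and of the unitary Shimura varieties of every signature at an odd inert prime.
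\end{abstract}

\section{Introduction}
\label{introduction}
Much of what is known about cycles on Shimura varieties in characteristic $p$ rests on an explicit knowledge of the basic locus (cf.\ \cite{KR11}, \cite{XZ17}).
Through the uniformization theorem of Rapoport-Zink \cite{RZ96}, this is a question about affine Deligne-Lusztig varieties for minuscule cocharacters.
The model answer is due to Vollaard-Wedhorn \cite{VW11}: for $\GU(1,n-1)$, one gets a disjoint union of classical Deligne-Lusztig varieties.
G\"ortz, He and Nie \cite{GH15}, \cite{GHN19} showed that such an answer is limited to a short list of cases.

Beyond this list, Shimada \cite{Shimada24} decomposed the supersingular locus for $\GU(2,n-2)$ into iterated $\A^1$-fibrations over Deligne-Lusztig varieties (see also \cite{FI21}).
Related descriptions are known for the Siegel case of genus $3$ and $4$ \cite{ST24}, for the cases of depth less than $2$ \cite{SV25}, and for superbasic $b$ \cite{dJO00}, \cite{HV18}.
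Li \cite{Li26} relates certain non-basic cases for $\GL_n$ to basic ones.
For a general group, the Deligne-Lusztig reduction method \cite{He14} produces pieces fibered over Deligne-Lusztig varieties.
However, the fibers involve $\Gm$ as well as $\A^1$, and the pieces are the output of a recursion which depends on many choices.
The aim of this paper is a closed description, with affine spaces as the only fibers, which holds for all minuscule cocharacters.

Let $G$ be a connected reductive group over the ring of integers of a non-archimedean local field, let $\mu$ be a dominant minuscule cocharacter, and let $X_\mu(b)$ be a non-empty affine Deligne-Lusztig variety in the affine Grassmannian $G(L)/K$.
The $\sigma$-centralizer $\J_b$ acts on it.
All schemes in this paper are perfect; see \S\ref{preliminaries} for the notation.
For $\eta$ in the Weyl orbit $W_0\mu$, let $\eta^\diamond$ be its $\sigma$-average, and let $\conv(\eta^\diamond)$ be the point of the dominant chamber nearest to $\eta^\diamond$.
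For $\GL_n$, one may view $\eta$ as a lattice path, and then $\conv(\eta)$ is the upper boundary of its convex hull.
Set
$$\Lambda_\mu(b)=\{\eta\in W_0\mu\mid \conv(\eta^\diamond)=\nu_b\},$$
where $\nu_b$ is the Newton point.
For each $\eta$, there is an element $u_\eta\in W_0$ such that $(t-u_\eta\sigma)^{-1}u_\eta\eta$ is dominant for all real $t>1$ close to $1$.

\begin{thm}[Theorem \ref{main theo}]
\label{main thm}
For each $\eta\in\Lambda_\mu(b)$, there are a parahoric subgroup $\J_\eta$ of $\J_b$, an irreducible Deligne-Lusztig variety $D_\eta$ for its reductive quotient, and a $\J_\eta$-equivariant Zariski-locally trivial bundle $Z_\eta\rightarrow D_\eta$ with fiber $\A^{\la\rho,\mu-u_\eta\eta\ra}$, together with a $\J_b$-equivariant bijective morphism
$$\bigsqcup_{\eta\in \Lambda_\mu(b)}\J_b\times^{\J_\eta}Z_\eta\longrightarrow X_\mu(b).$$
This morphism is a piecewise isomorphism.
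We have
$$\dim D_\eta=\la\rho,\eta+u_\eta\eta-2\nu_b\ra,\qquad \dim Z_\eta=\la\rho,\mu+\eta-2\nu_b\ra.$$
\end{thm}

Here a {\it piecewise isomorphism} is a morphism which is an isomorphism over each member of some finite partition of the target into locally closed subschemes.
We do not prove that each $Z_\eta\rightarrow X_\mu(b)$ is an immersion, and we say nothing about closure relations.
In this respect, the stratifications of \cite{VW11}, \cite{GH15} and \cite{Shimada24} give more information in the cases which they cover.

Theorem \ref{main thm} comes from a decomposition of the whole double coset $K\vp^\mu K$.
This depends on a real parameter, and it connects the Ekedahl-Oort stratification to the Newton stratification.

\begin{thm}[Theorem \ref{family} \& Theorem \ref{non-empty}]
\label{family thm}
For all real $t>1$ outside a finite set, there is a canonical partition $K\vp^\mu K=\bigsqcup_{\eta\in W_0\mu}\cS^t_\eta$ into subsets stable under $\sigma$-conjugation by $K$, which is locally constant in $t$.
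\begin{enumerate}[(i)]
\item If $t>2$, then it is the Ekedahl-Oort stratification.
\item If $t$ is close to $1$, then $\cS^t_\eta$ lies in a single $\sigma$-conjugacy class of $G(L)$, whose Newton point is $\conv(\eta^\diamond)$.
\end{enumerate}
\end{thm}

The weights $\eta$ for which $Z_\eta$ has top dimension index the $\J_b$-orbits of irreducible components (Corollary \ref{components}).
So Theorem \ref{main thm} extends to all of $X_\mu(b)$ the principle of the Chen-Zhu conjecture, proved in \cite{XZ17}, \cite{HV18}, \cite{ZZ20} and \cite{Nie22}, that components are counted by weights.
The closest earlier work in this direction is due to Shimada \cite{Shimada26}.
For basic $b$ and an irreducible root system, he showed that the $\J$-strata with parahoric stabilizer form $|\Lambda_\mu(b)|$ orbits, and that their dimensions have the form $\la\rho,\mu+\eta\ra$.
He also showed that these strata cover $X_\mu(b)$ only if the depth is less than $2$ or $b$ is superbasic.
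Our pieces always cover it.
Lattice paths also appear in Kret's computation \cite{Kret12} of the cohomology of some basic loci.

For the classical supersingular loci, we obtain the following.

\begin{thm}[Theorem \ref{global}]
Let $p>2$, and assume that the level is hyperspecial at $p$ and sufficiently small away from $p$.
Then the basic locus of any Shimura variety of Hodge type is the bijective image of a finite disjoint union of copies of the $Z_\eta$.
The number of indices $\eta$ is $\binom{g}{\lfloor g/2\rfloor}$ in the Siegel case of genus $g$, and it is
$\binom{\lfloor n/2\rfloor}{\lfloor r/2\rfloor}\binom{\lceil n/2\rceil}{\lceil r/2\rceil}$
for $\GU(r,n-r)$ at an inert prime.
\end{thm}

The construction is as follows.
We regard a point $x\in X_\mu(b)$ as a vertex of the Bruhat-Tits building.
By the contraction principle, there is a unique point $y$ which lies on the segment from $x$ to $b\sigma(y)$, at the fraction $1/t$ of its length.
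We sort the points $x$ by the relative position of $x$ and $y$.
For $t$ close to $1$, the point $y$ runs through Deligne-Lusztig varieties.
The equations for $x$ in terms of $y$ are again a contraction, now for the Moy-Prasad filtration at $y$, and so their solutions form an affine space.

Several ingredients have precedents.
The point $y$ is the analogue of Browder's approximation \cite{Browder67} to a fixed point of a non-expanding map.
The metric geometry of $b\sigma$ was used in \cite{HN14} and \cite{CN16}.
For $\GL_n$, the passage from $\eta$ to $u_\eta$ is a variant of the inversion of the sweep map \cite{ALW15}, and maps which add a vector and then sort the coordinates were used for a related purpose in \cite{MTW19}.
Solving equations along a Moy-Prasad filtration goes back to \cite{GKM06} and \cite{GHKR10}.

In \S\ref{preliminaries} we collect the standard facts which we need.
In \S\ref{family section} we construct the partitions and prove Theorem \ref{family thm}.
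In \S\ref{geometric structure} we prove Theorem \ref{main thm} and apply it to irreducible components and cohomology.
Shimura varieties are treated in \S\ref{Shimura}.

\section{Preliminaries}
\label{preliminaries}
We take perfections in equal characteristic as well, and we often identify a scheme with its set of $\aFq$-points.
See \cite{Zhu17} and \cite{BS17} for loop groups and affine flag varieties in mixed characteristic.

\subsection{Notation}
Fix a non-archimedean local field $F$ with uniformizer $\vp$ and residue field $\F_q$.
Write $L$ for its completed maximal unramified extension, $\cO\subset L$ for the ring of integers, and $\sigma$ for the Frobenius.
Let $G$ be a connected reductive group over $\cO_F$, with a maximal torus and a Borel subgroup $T\subset B$ over $\cO_F$.
Put $K=G(\cO)$.
We have the roots $\Phi\supset\Phi_+$, the half sum $\rho$ of $\Phi_+$, the finite Weyl group $W_0$, the group $\tW=X_*(T)\rtimes W_0$ and the affine Weyl group $W_a\subseteq\tW$.
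A lift of $w\in\tW$ to $G(L)$ is denoted by $\dot w$.

Put $V=X_*(T)\otimes\R$, on which $\vp^\lambda\in\tW$ acts as the translation by $\lambda$.
Fix an inner product on $V$ invariant under $W_0$ and $\sigma$.
Let $V_+$ be the closed dominant chamber.
For $x\in V$, let $x_+$ be its dominant $W_0$-conjugate and $x^\diamond$ its $\sigma$-average.
We write $x\le x'$ if $x'-x$ is a non-negative combination of positive coroots.
The map $x\mapsto x_+$ is $1$-Lipschitz, and $x\le x_+$.
The point $\nu=\conv(x)$ of $V_+$ nearest to $x$ is characterized by
\begin{equation}
\label{conv}
\nu\in V_+,\qquad x\le\nu,\qquad (\nu-x)\perp\nu.
\end{equation}

Throughout, $\mu$ is dominant and minuscule, i.e., $\la\alpha,\mu\ra\in\{0,1\}$ for $\alpha\in\Phi_+$.
For $\eta\in W_0\mu$, we have
\begin{equation}
\label{count}
|\{\alpha\in\Phi_+\mid \la\alpha,\eta\ra=\pm1\}|=\la\rho,\mu\pm\eta\ra,
\end{equation}
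because the sum of these two numbers is $\la2\rho,\mu\ra$ and their difference is $\la2\rho,\eta\ra$.

\subsection{The Bruhat-Tits Building}
An {\it affine root} is a function $a(x)=m-\la\alpha,x\ra$ on $V$ with $\alpha\in\Phi$ and $m\in\Z$.
Put $U_a=U_\alpha(\vp^m\cO)$ and $U_a(c)=U_\alpha([c]\vp^m)$, where $[c]$ is the Teichm\"uller lift of $c\in\aFq$.
For $x\in V$, the parahoric subgroup $P_x$ is generated by $T(\cO)$ and the $U_a$ with $a(x)\geq0$.
Thus $P_0=K$.
The Moy-Prasad subgroup $P_{x,r}$ (resp.\ $P_{x,r+}$) is generated by a congruence subgroup of $T(\cO)$ and the $U_a$ with $a(x)\geq r$ (resp.\ $a(x)>r$).
These subgroups are normal in $P_x$.
The quotient $P_x/P_{x,0+}$ is connected reductive, and its roots are the $a$ with $a(x)=0$.
For $r>0$, the quotient $P_{x,r}/P_{x,r+}$ is a vector group.

Let $\cB\supset V$ be the extended building of $G$ over $L$.
We use the following standard facts (see \cite[\S\S3.2, 7.4]{BT72} and \cite{KP23}).
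\begin{enumerate}[(B1)]
\item The space $\cB$ is a complete CAT(0) space, on which $G(L)\rtimes\la\sigma\ra$ acts by isometries.
The stabilizer of $0$ in $G(L)$ is $K$.
Every $K$-orbit meets $V_+$ in exactly one point, and the resulting map $\cB\rightarrow V_+$ is continuous.
\item For $t>1$ and $y\in\cB$, let $y/t$ be the point of the geodesic $[0,y]$ at distance $d(0,y)/t$ from $0$.
The map $y\mapsto y/t$ is $K$-equivariant, and it is $1/t$-Lipschitz by the CAT(0) inequality.
\item The stabilizer of $x\in V$ in $K$ is $K\cap P_x$.
Its image in $G(\aFq)$ is the parabolic subgroup with roots $\{\alpha\mid\la\alpha,x\ra\le0\}$.
\item Each $g\in G(L)$ agrees with some element of $\tW$ on $V\cap g^{-1}V$.
\item The stabilizer $W(x)$ of $x\in V$ in $W_a$ is generated by the reflections in the affine roots vanishing at $x$.
We have $P_x\backslash G(L)/P_y=W(x)\backslash\tW/W(y)$.
\end{enumerate}

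For $x,y\in V$, let $R(x,y)$ be the finite set of affine roots $a$ with $a(x)>0>a(y)$.
We order it so that $a(x)$ is non-decreasing.
The next lemma gives the usual coordinates on a Schubert cell.

\begin{lemm}
\label{cell}
Assume that every affine root vanishing at $x$ vanishes at $y$.
Then $\xi\mapsto\prod_{a}U_a(\xi_a)$ induces an isomorphism
$$\A^{R(x,y)}\xrightarrow{\sim}P_x/(P_x\cap P_y)\cong P_xP_y/P_y.$$
Two points lie in the same $P_{x,r+}$-orbit if and only if they have the same coordinates $\xi_a$ for all $a$ with $a(x)\le r$.
\end{lemm}
\begin{proof}
By the assumption, $P_x\cap P_y$ surjects onto $P_x/P_{x,0+}$.
For $r>0$, the lines attached to the $a\in R(x,y)$ with $a(x)=r$ span a complement to the image of $P_{x,r}\cap P_y$ in $P_{x,r}/P_{x,r+}$.
Both statements follow by induction on $r$.
\end{proof}

\subsection{Classical and Affine Deligne-Lusztig Varieties}
\label{DL}
Let $\mathbf G$ be a connected reductive group over $\aFq$ with a Frobenius endomorphism $\phi$, and let $\mathbf P$ be a parabolic subgroup with a $\phi$-stable Levi subgroup.
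The associated {\it Deligne-Lusztig variety} is
$$\{g\mathbf P\in\mathbf G/\mathbf P\mid g^{-1}\phi(g)\in\mathbf P\phi(\mathbf P)\}.$$
It has pure dimension $\dim\mathbf P/(\mathbf P\cap\phi(\mathbf P))$.
By \cite{BR06}, it is irreducible if and only if no proper $\phi$-stable parabolic subgroup contains $\mathbf P$.

For $b\in G(L)$, we put
$$X_\mu(b)=\{gK\mid g^{-1}b\sigma(g)\in K\vp^\mu K\},\qquad \J_b=\{g\in G(L)\mid g^{-1}b\sigma(g)=b\}.$$
The $\sigma$-conjugacy class $[b]$ is determined by the Newton point $\nu_b\in V_+$ and the Kottwitz point $\kappa(b)$ \cite{Kottwitz85}.
The map $\kappa$ is constant on $K\vp^\mu K$.

Let $\mathbf a=\{x\in V\mid 0\le\la\alpha,x\ra\le1\text{ for all }\alpha\in\Phi_+\}$, and let $I\subseteq K$ be the Iwahori subgroup fixing $\mathbf a$.
For $\eta\in W_0\mu$, let $m_\eta$ be the shortest element of $W_0\vp^\eta$, so that $m_\eta\mathbf a\subset V_+$.
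The {\it Ekedahl-Oort stratification} \cite[Theorem 3.2.1]{GH15} is
\begin{equation}
\label{EO}
K\vp^\mu K=\bigsqcup_{\eta\in W_0\mu}K\cdot_\sigma I\dot m_\eta I,
\end{equation}
where $\cdot_\sigma$ denotes $\sigma$-conjugation.

We call $Z\rightarrow D$ an {\it affine bundle of rank $e$} if, Zariski-locally on $D$, it is isomorphic to the projection $D\times\A^e\rightarrow D$.
The transition maps are not required to be linear.

\section{Deformation of the Ekedahl-Oort Stratification}
\label{family section}
\subsection{Computation in the Apartment}
Let $w=u\vp^\eta$ with $u\in W_0$ and $\eta\in W_0\mu$.
Then $w\sigma(x)=u\sigma(x)+u\eta$ for $x\in V$.
Since $u\sigma$ has finite order, the equation $w\sigma(v)=tv$ has, for each $t>1$, the unique solution
$$v_w(t)=(t-u\sigma)^{-1}u\eta.$$
This is a rational function of $t$ with coefficients in $X_*(T)_\Q$.

\begin{lemm}
\label{generic}
Let $t>1$ be transcendental, and put $v=v_w(t)$.
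\begin{enumerate}[(i)]
\item If an affine root vanishes at $v$ or at $tv$, then it vanishes at $v$, at $tv$, and at $(w\sigma)^i(0)$ for all $i\in\Z$.
\item Let $w'=u'\vp^{\eta'}$ with $u'\in W_0$ and $\eta'\in W_0\mu$.
If $v_{w'}(t)=v$, then $w'w^{-1}$ lies in $W_0$ and fixes $v$.
In particular, $\eta'=\eta$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $V_w$ be the affine span of $\{v_w(s)\mid s>1\}$.
It is a linear subspace, because $v_w(s)\to0$ as $s\to\infty$.
Hence $w\sigma(v_w(s))=sv_w(s)\in V_w$, and so $w\sigma(V_w)=V_w$.
Thus $V_w$ contains all the points listed in (i).
Let $a$ be an affine root.
If $a(v)=0$, then $a(v_w(s))\in\Q(s)$ has a transcendental zero, so $a$ vanishes on $V_w$.
If $a(tv)=0$, we apply this to the affine root $a\circ w\sigma$ and reach the same conclusion.
This proves (i).

In (ii), the element $w'w^{-1}$ lies in $W_a$ and fixes $tv$.
By (B5) and (i), it is a product of reflections fixing both $0$ and $v$.
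\end{proof}

For $\eta\in W_0\mu$ and $t>1$, the map $x\mapsto(\sigma(x)+\eta)_+/t$ is a contraction of $V_+$.
We denote its fixed point by $v_\eta(t)$.
It is continuous in $t$.
By definition, $v_\eta(t)$ is the unique dominant vector of the form $v_w(t)$ with $w\in W_0\vp^\eta$.

Let $\Sigma$ be the set of $t>1$ such that $v_\eta(t)=v_{\eta'}(t)$ for some $\eta\neq\eta'$.
By Lemma \ref{generic} (ii), the rational functions $v_w$ and $v_{w'}$ differ whenever $\eta\neq\eta'$.
So $\Sigma$ is a finite set of algebraic numbers.

\subsection{Fixed Points in the Building}
Let $g\in G(L)$ and $t>1$.
By (B1) and (B2), the map $y\mapsto g\sigma(y)/t$ is a contraction of $\cB$.
We denote its fixed point by $y_t(g)$.
It is continuous in $t$, and
\begin{equation}
\label{equivariance}
y_t(h^{-1}g\sigma(h))=h^{-1}y_t(g)\qquad(h\in K).
\end{equation}
We define
$$\cS^t_\eta=\{g\in K\vp^\mu K\mid y_t(g)\in K\cdot v_\eta(t)\}.$$

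\begin{lemm}
\label{normal form}
Let $g\in K\vp^\mu K$ and $t>1$.
Then there exist $h\in K$ and $w\in W_0\vp^\mu W_0$ such that $v=v_w(t)$ is dominant, $y_t(g)=hv$ and $h^{-1}g\sigma(h)\in\dot w\sigma(K\cap P_v)$.
\end{lemm}
\begin{proof}
Put $y=y_t(g)$.
Choose $h\in K$ such that $x=h^{-1}g\sigma(y)$ lies in $V_+$, and put $v=x/t$.
Then $y=hv$.
We may still multiply $h$ on the right by an element of $K\cap P_x$, since this group fixes $x$ and $v$.

As $\mu$ is minuscule, $K\vp^\mu K/K$ is a partial flag variety of $G(\aFq)$, whose $T$-fixed points are the $\vp^\lambda K$ with $\lambda\in W_0\mu$.
By (B3) and the Bruhat decomposition, every orbit of $K\cap P_x$ on it contains such a point.
So we may assume that $h^{-1}g\cdot0=\lambda\in W_0\mu$.

Now $g'=h^{-1}g\sigma(h)$ sends $0$ to $\lambda$ and $\sigma(v)$ to $tv$.
By (B4), some $w\in\tW$ does the same.
Then $w\in\vp^\lambda W_0$ and $v=v_w(t)$.
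Moreover, $\dot w^{-1}g'$ fixes $0$ and $\sigma(v)$, so it lies in $\sigma(K\cap P_v)$.
\end{proof}

\begin{prop}
\label{fiber}
Let $t>1$ be transcendental.
Choose $w\in W_0\vp^\eta$ such that $v=v_w(t)$ is dominant, and put $H=K\cap P_v$.
Then
$$\{g\in K\vp^\mu K\mid y_t(g)=v\}=H\dot w\sigma(H).$$
\end{prop}
\begin{proof}
If $g=h\dot w\sigma(h')$ with $h,h'\in H$, then $g\sigma(v)/t=h(tv)/t=hv=v$.
Conversely, assume that $y_t(g)=v$, and let $h,w'$ be given by Lemma \ref{normal form}.
By (B1), we have $v_{w'}(t)=v$ and $h\in H$.
So $g\in H\dot w'\sigma(H)$.
By Lemma \ref{generic} (ii), we have $\dot w'\in H\dot w$.
\end{proof}

\begin{theo}
\label{family}
For $t\in(1,\infty)\setminus\Sigma$, we have $K\vp^\mu K=\bigsqcup_{\eta\in W_0\mu}\cS^t_\eta$.
Each $\cS^t_\eta$ is stable under $\sigma$-conjugation by $K$, and it is locally constant in $t$.
If $t>2$, then $\cS^t_\eta=K\cdot_\sigma I\dot m_\eta I$.
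\end{theo}
\begin{proof}
The sets cover $K\vp^\mu K$ by Lemma \ref{normal form}, they are disjoint by (B1), and they are stable by (\ref{equivariance}).
For fixed $g$, the finitely many sets $\{t\mid g\in\cS^t_\eta\}$ are closed by continuity.
They partition each interval disjoint from $\Sigma$, so such an interval meets only one of them.

Let $t>2$.
The alcove $m_\eta\sigma(\mathbf a)=m_\eta\mathbf a$ is dominant and contains a point of $W_0\mu$.
So positive roots take values in $[0,2]$ on it, and the contraction $x\mapsto m_\eta\sigma(x)/t$ preserves $\mathbf a$.
Its fixed point therefore lies in $\mathbf a$ and equals $v_\eta(t)$.
This point is fixed by $I=\sigma(I)$.
The first line of the proof of Proposition \ref{fiber} now gives $K\cdot_\sigma I\dot m_\eta I\subseteq\cS^t_\eta$.
By (\ref{EO}), all these inclusions are equalities.
\end{proof}

\subsection{Non-Empty Pieces}
\label{near 1}
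Choose $t_0>1$ such that the interval $(1,t_0)$ contains no point of $\Sigma$ and no zero of any non-zero function $\la\alpha,v_w(\cdot)\ra$, where $\alpha\in\Phi$ and $w\in W_0\vp^\mu W_0$.
On this interval, the dominance of $v_w(s)$ does not depend on $s$.
So for each $\eta$, we can fix
$$w_\eta=u_\eta\vp^\eta\quad\text{with}\quad v_{w_\eta}(s)=v_\eta(s)\quad\text{for all } 1<s<t_0.$$
We write $\cS_\eta$ for the set $\cS^s_\eta$ with $s$ in this interval.
When $\eta$ is fixed, we abbreviate
$$w=w_\eta,\qquad u=u_\eta,\qquad \lambda=u\eta=w\sigma(0),\qquad A=u\sigma.$$
Let $\nu$ be the projection of $\lambda$ to the first summand of the orthogonal decomposition $V=V^A\oplus(1-A)V$.

\begin{lemm}
\label{Newton}
We have $u\nu=\sigma(\nu)=\nu$ and $\nu=\nu_{\dot w}=\conv(\eta^\diamond)$.
\end{lemm}
\begin{proof}
We have $\nu=\lim_{s\to1}(s-1)v_\eta(s)$, so $\nu$ is dominant.
If $N$ is sufficiently divisible, then $(w\sigma)^N$ is the translation by $N\nu$.
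Hence $\nu=\nu_{\dot w}$.
Since $u\sigma(\nu)=\nu$ and $\sigma(\nu)$ is dominant, we get $\sigma(\nu)=\nu$ and $u\nu=\nu$.
It follows that $\eta^\diamond$, $\eta$, $\lambda$ and $\nu$ have the same inner product with $\nu$.
So $(\nu-\eta^\diamond)\perp\nu$.

Finally, $sv_\eta(s)=(\sigma v_\eta(s)+\eta)_+\geq\sigma v_\eta(s)+\eta$.
Taking $\sigma$-averages, we get $(s-1)v_\eta(s)^\diamond\geq\eta^\diamond$.
Letting $s\to1$, we get $\nu\geq\eta^\diamond$.
We conclude by (\ref{conv}).
\end{proof}

\begin{lemm}
\label{choice}
There is a transcendental number $t\in(1,t_0)$ with the following property.
For each $\eta$, putting $v=v_\eta(t)$, there is a point $z\in V$ such that:
\begin{enumerate}[(i)]
\item $w\sigma(z)=z+\nu$ and $v-z\in(1-A)V$.
\item If an affine root $a=m-\alpha$ vanishes at $z$, then $\la\alpha,\nu\ra=0$.
\item If an affine root is positive at $z$, then it is positive at $v$.
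\end{enumerate}
\end{lemm}
\begin{proof}
Let $z_0\in(1-A)V$ be the solution of $(1-A)z_0=\lambda-\nu$, and put
$$z=\frac{\nu}{t-1}+z_0.$$
Then $v-z=(t-A)^{-1}(\lambda-\nu)-z_0$.
So (i) holds, and $v-z\to0$ as $t\to1$.

Fix a real transcendental number $\theta$, and take $1/(t-1)=\theta+l$ with $l$ a large integer.
Choose $N\geq 1$ with $N\nu,Nz_0\in X_*(T)$.
Then $a(z)\in-\theta\la\alpha,\nu\ra+\frac1N\Z$ for $a=m-\alpha$.
This proves (ii).
It also shows that the non-zero values $a(z)$ are bounded away from $0$ independently of $l$.
Hence (iii) holds for all $\eta$ if $l$ is large.
\end{proof}

We fix such a number $t$ from now on.
For a given $\eta$, we take $v$ and $z$ as above and put
$$\phi(g)=\dot w\sigma(g)\dot w^{-1},\qquad H=K\cap P_v,\qquad P=P_v,\qquad Q=P_z.$$
Then $H\subseteq P\subseteq Q$ by Lemma \ref{choice} (iii).
We have $\phi(U_a)=U_{a\circ(w\sigma)^{-1}}$ and $\phi(P_{x,r})=P_{w\sigma(x),r}$.
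Since the loop group is perfect, $\phi$ is an automorphism of it over $\aFq$.

Let $M$ be the centralizer of $\nu$ in $G$.
By Lemma \ref{Newton}, it is defined over $F$, and $\dot w$ is a basic element of $M(L)$.
Thus $\J_{\dot w}=M(L)^\phi$ \cite{Kottwitz85}.
The parahoric subgroup $Q_M=Q\cap M(L)$ of $M(L)$ is $\phi$-stable by Lemma \ref{choice} (i).
So $\J_{\dot w}\cap Q=Q_M^\phi$ is a parahoric subgroup of $\J_{\dot w}$.
By Lemma \ref{choice} (ii), the groups $Q_M$ and $Q$ have the same reductive quotient $\mathbf G_\eta$.
The map $\phi$ induces a Frobenius endomorphism of $\mathbf G_\eta$.

The proof of the next lemma follows the argument for fundamental alcoves in \cite{GHKR10}.

\begin{lemm}
\label{Lang}
Every element of $Q\phi(Q)$ has the form $h^{-1}\phi(h)$ with $h\in Q$.
\end{lemm}
\begin{proof}
Consider the action $g\mapsto h^{-1}g\phi(h)$ of $Q$.
Since $g_1\phi(g_2)$ and $g_2g_1$ lie in the same orbit for $g_1,g_2\in Q$, it suffices to move any $g\in Q$ to $1$.
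Write $Q_r=P_{z,r}$.
By Lang's theorem for $\mathbf G_\eta$, an element of $Q_M$ moves $g$ into $Q_{0+}$.
As $Q$ is complete, it remains to show that for $r>0$, any $g\in Q_r$ is moved into $Q_{r+}$ by an element of $Q_r$.

Write $g\equiv g_+g_0g_-$ modulo $Q_{r+}$, where $g_0\in Q_r\cap M(L)$ and $g_\pm$ is a product of elements of groups $U_a$ with $a=m-\alpha$, $a(z)=r$ and $\pm\la\alpha,\nu\ra>0$.
We have $a((w\sigma)^{\mp1}z)=a(z)\pm\la\alpha,\nu\ra$.
Hence $\phi(g_+)$ and $\phi^{-1}(g_-)$ lie in $Q_{r+}$.
By Lang's theorem for a vector group, there is $h_0\in Q_r\cap M(L)$ with $h_0^{-1}g_0\phi(h_0)\in Q_{r+}$.
Put $h=g_+h_0\phi^{-1}(g_-)^{-1}$.
Then $h\equiv g_+h_0$ and $\phi(h)\equiv\phi(h_0)g_-^{-1}$ in the abelian group $Q_r/Q_{r+}$.
So $h^{-1}g\phi(h)\in Q_{r+}$.
\end{proof}

\begin{theo}
\label{non-empty}
We have $\cS_\eta\subseteq[\dot w_\eta]$.
In particular, if $\kappa(b)=\kappa(\vp^\mu)$, then
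$$[b]\cap K\vp^\mu K=\bigsqcup_{\eta\in\Lambda_\mu(b)}\cS_\eta.$$
\end{theo}
\begin{proof}
By Proposition \ref{fiber}, we have $\cS_\eta=K\cdot_\sigma(H\phi(H)\dot w)$.
By Lemma \ref{Lang}, each element of $H\phi(H)\dot w$ has the form $h^{-1}\phi(h)\dot w=h^{-1}\dot w\sigma(h)$.
The second statement follows from Theorem \ref{family} and Lemma \ref{Newton}.
\end{proof}

\section{Geometric Structure of the Pieces}
\label{geometric structure}
We continue with the notation of \S\ref{near 1}.

\subsection{Affine Bundles over Deligne-Lusztig Varieties}
Put $P'=\phi(P)=P_{tv}$ and $H'=\phi(H)=P_\lambda\cap P'$.
We define locally closed subschemes of finite-dimensional homogeneous spaces by
\begin{align*}
Z_\eta&=\{gH\in Q/H\mid g^{-1}\phi(g)\in HH'\},\\
D_\eta&=\{gP\in Q/P\mid g^{-1}\phi(g)\in PP'\}.
\end{align*}
The group $Q_M^\phi$ acts on both, and the projection $Z_\eta\rightarrow D_\eta$ is equivariant.

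Let $\mathbf P_\eta\subseteq\mathbf G_\eta$ be the image of $P$.
It is the parabolic subgroup with roots $\{a\mid a(z)=0,\ a(v)\geq0\}$.
The roots of $\phi(\mathbf P_\eta)$ are $\{a\mid a(z)=0,\ a(tv)\geq0\}$.
By Lemma \ref{generic} (i), the Levi subgroup of $\mathbf P_\eta$ containing $T$ is $\phi$-stable.

\begin{prop}
\label{base}
The scheme $D_\eta$ is the Deligne-Lusztig variety of $(\mathbf G_\eta,\mathbf P_\eta,\phi)$.
It is irreducible of dimension $\la\rho,\eta+\lambda-2\nu\ra$.
\end{prop}
\begin{proof}
Put $P_M=P\cap M(L)$.
Then $Q/P=Q_M/P_M=\mathbf G_\eta/\mathbf P_\eta$.
For the first statement, it is enough to show that $Q_M\cap PP'=P_M\phi(P_M)$.
By the Bruhat decomposition of $\mathbf G_\eta$, any element of $Q_M$ lies in $P_M\dot x\phi(P_M)$ for some $x\in W(z)$.
If it also lies in $PP'$, then $x\in W(v)W(tv)=W(v)$ by (B5) and Lemma \ref{generic} (i).
So $\dot x\in P_M$, as required.

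Suppose that a proper $\phi$-stable parabolic subgroup contains $\mathbf P_\eta$.
Let $f$ be the sum of the affine roots of its unipotent radical.
Then $f(z)=0$, $f(v)>0$ and $f\circ w\sigma=f$.
The last equality shows that the linear part of $f$ vanishes on $(1-A)V$.
This contradicts $v-z\in(1-A)V$.
Hence $D_\eta$ is irreducible by \S\ref{DL}.

By \S\ref{DL} again, $\dim D_\eta$ is the number of $a\in R(v,tv)$ with $a(z)=0$.
Lemma \ref{choice}, applied to $\pm a$ and $\pm a\circ w\sigma$, shows that the other elements of $R(v,tv)$ form the set $R(z,z+\nu)$.
It also shows that $R(z,z+N\nu)$ is the disjoint union of the sets $R(z+i\nu,z+(i+1)\nu)$ for $0\le i<N$, which are carried to one another by powers of $w\sigma$.
Since $|R(z,z+N\nu)|=N\la2\rho,\nu\ra+O(1)$, we get $|R(z,z+\nu)|=\la2\rho,\nu\ra$.
Thus
$$\dim D_\eta=|R(v,tv)|-\la2\rho,\nu\ra.$$

The point $v$ lies on the segment $[0,tv]$.
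So $R(tv,0)=R(tv,v)\sqcup R(v,0)$ by Lemma \ref{generic} (i).
Applying $w\sigma$, we see that $|R(v,0)|=|R(tv,\lambda)|$.
Therefore
$$|R(v,tv)|=|R(tv,v)|=|R(tv,0)|-|R(tv,\lambda)|.$$
The integers $a(0)$ and $a(\lambda)$ differ by at most $1$.
So the right-hand side is $|E'|-|E|$, where
\begin{align*}
E&=\{a\mid a(tv)>0,\ a(0)=0,\ a(\lambda)=-1\},\\
E'&=\{a\mid a(tv)>0,\ a(0)=-1,\ a(\lambda)=0\}.
\end{align*}
Recall that $v$ is dominant.
By Lemma \ref{generic} (i), a root vanishing at $v$ vanishes at $\lambda$ and at $(w\sigma)^{-1}(0)=-\sigma^{-1}(\eta)$.
Hence $E$ consists of the functions $\la\alpha,\cdot\ra$ with $\alpha\in\Phi_+$ and $\la\alpha,\lambda\ra=-1$.
Likewise, $a\mapsto a\circ w\sigma$ identifies $E'$ with the set of $\alpha\in\Phi_+$ such that $\la\alpha,\sigma^{-1}(\eta)\ra=1$.
By (\ref{count}), we get $|E|=\la\rho,\mu-\lambda\ra$ and $|E'|=\la\rho,\mu+\eta\ra$.
This gives the dimension.
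\end{proof}

\begin{prop}
\label{bundle}
The projection $Z_\eta\rightarrow D_\eta$ is an affine bundle of rank $\la\rho,\mu-\lambda\ra$.
\end{prop}
\begin{proof}
We first choose good local sections.
The map $Q\rightarrow Q/P$ has a section over each translate of the big cell, given by a product of elements $U_a(c)$.
So $D_\eta$ is covered by open subsets $U$ over which there is a section $g\colon U\rightarrow Q$.
Then $g^{-1}\phi(g)$ defines a morphism $U\rightarrow PP'/P'$.
By Lemma \ref{cell} and Lemma \ref{generic} (i), it lifts to a morphism $h\colon U\rightarrow P$.
After replacing $g$ by $gh$, we may therefore assume that
$$\gamma=g^{-1}\phi(g)\quad\text{takes values in }P'.$$

Next, we write down the equations of $Z_\eta$ over $U$.
Put $R=R(v,0)$ and $\pi(\xi)=\prod_{a\in R}U_a(\xi_a)$.
By Lemma \ref{cell} and Lemma \ref{generic} (i), the map $(s,\xi)\mapsto g(s)\pi(\xi)H$ identifies $U\times\A^R$ with the inverse image of $U$ in $Q/H$.
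Also, $\xi\mapsto\phi(\pi(\xi))H'$ is an isomorphism $\A^R\cong P'/H'$.
For $a\in R$, we have
\begin{equation}
\label{deeper}
a(tv)=a(v)+(t-1)(a(v)-a(0))>a(v)>0.
\end{equation}
In particular, $\pi(\xi)\in P'$.
The point $(s,\xi)$ lies in $Z_\eta$ if and only if the element $\pi(\xi)^{-1}\gamma(s)\phi(\pi(\xi))$ of $P'$ lies in
$$P'\cap HH'=(P'\cap H)H'=(P'\cap K)H'.$$
The last equality holds because $P'\cap K$ fixes the segment $[0,tv]$, which contains $v$.

Under the identification $P'/H'\cong P'\vp^\lambda K/K$, the subset $(P'\cap K)H'/H'$ is the orbit of $\vp^\lambda K$ in the flag variety $K\vp^\mu K/K$ under the parabolic subgroup attached to $tv$ in (B3).
The Levi subgroup of this parabolic subgroup fixes $\vp^\lambda K$ by Lemma \ref{generic} (i).
So the orbit is a single Schubert cell, and
$$\A^E\xrightarrow{\sim}(P'\cap K)H'/H',\qquad c\mapsto\epsilon(c)H',\qquad\epsilon(c)=\prod_{a\in E}U_a(c_a),$$
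where $E$ is the set in the proof of Proposition \ref{base}.
Define a morphism $U\times\A^E\times\A^R\rightarrow\A^R$, $(s,c,\xi)\mapsto\Psi_{s,c}(\xi)$ by
$$\phi(\pi(\Psi_{s,c}(\xi)))H'=\gamma(s)^{-1}\pi(\xi)\epsilon(c)H'.$$
We have shown that
$$Z_\eta|_U\cong\{(s,c,\xi)\in U\times\A^E\times\A^R\mid\Psi_{s,c}(\xi)=\xi\}.$$

Finally, we solve these equations.
Let $r>0$, and suppose that $\xi_a=\xi'_a$ for all $a\in R$ with $a(v)<r$.
By (\ref{deeper}), the elements $\pi(\xi)$ and $\pi(\xi')$ are congruent modulo the normal subgroup $P_{tv,r+}=\phi(P_{v,r+})$ of $P'$.
Since $\gamma(s),\epsilon(c)\in P'$, the points $\pi(\Psi_{s,c}(\xi))H$ and $\pi(\Psi_{s,c}(\xi'))H$ lie in the same $P_{v,r+}$-orbit.
By Lemma \ref{cell},
$$\Psi_{s,c}(\xi)_a=\Psi_{s,c}(\xi')_a\quad\text{for all $a\in R$ with $a(v)\le r$}.$$
The function $a\mapsto a(v)$ takes at most $|R|$ values on $R$.
So the $|R|$-th iterate of $\Psi_{s,c}$ is constant.
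Thus $\Psi_{s,c}$ has the unique fixed point $\Psi_{s,c}^{|R|}(0)$, which is a morphism in $(s,c)$.
Hence $Z_\eta|_U\cong U\times\A^E$ over $U$.
\end{proof}

Let $b\in G(L)$ with $\kappa(b)=\kappa(\vp^\mu)$.
For $\eta\in\Lambda_\mu(b)$, Lemma \ref{Newton} allows us to choose $g_\eta\in G(L)$ with $g_\eta^{-1}b\sigma(g_\eta)=\dot w_\eta$.
Then
$$\J_\eta=\J_b\cap g_\eta Qg_\eta^{-1}=g_\eta Q_M^\phi g_\eta^{-1}$$
is a parahoric subgroup of $\J_b$.
It acts on $Z_\eta$ and $D_\eta$ through its isomorphism with $Q_M^\phi$.
We regard $\J_b\times^{\J_\eta}Z_\eta$ as a disjoint union of copies of $Z_\eta$ indexed by $\J_b/\J_\eta$.

\begin{theo}
\label{main theo}
The $\J_b$-equivariant morphism
$$f\colon\bigsqcup_{\eta\in\Lambda_\mu(b)}\J_b\times^{\J_\eta}Z_\eta\longrightarrow X_\mu(b),\qquad(j,gH)\mapsto jg_\eta gK$$
is quasi-compact and bijective.
It is an isomorphism over each member of a finite partition of $X_\mu(b)$ into $\J_b$-stable locally closed subschemes.
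The image of the term indexed by $\eta$ is $\{gK\mid g^{-1}b\sigma(g)\in\cS_\eta\}$.
Each $Z_\eta$ is an affine bundle of rank $\la\rho,\mu-u_\eta\eta\ra$ over the irreducible Deligne-Lusztig variety $D_\eta$, and $\dim Z_\eta=\la\rho,\mu+\eta-2\nu_b\ra$.
\end{theo}
\begin{proof}
The last sentence follows from Proposition \ref{base} and Proposition \ref{bundle}.
By Theorem \ref{non-empty}, the sets $X^\eta=\{gK\mid g^{-1}b\sigma(g)\in\cS_\eta\}$ with $\eta\in\Lambda_\mu(b)$ partition $X_\mu(b)$.
To study one of them, we may assume that $b=\dot w$ and $g_\eta=1$.

By (\ref{equivariance}), each coset in $X^\eta$ has a representative $g$ with $y_t(g^{-1}b\sigma(g))=v$, and $gH$ is uniquely determined.
So Proposition \ref{fiber} gives a bijection
$$\{gH\in G(L)/H\mid g^{-1}\phi(g)\in HH'\}\longrightarrow X^\eta.$$
If $gH$ lies in the left-hand side, then $g^{-1}\phi(g)=h^{-1}\phi(h)$ for some $h\in Q$ by Lemma \ref{Lang}.
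This means that $gh^{-1}\in\J_b$.
Hence the left-hand side is the disjoint union of the $jZ_\eta$ for $j\in\J_b/\J_\eta$.
So $f$ is bijective on $\aFq$-points.

The set of $j\in\J_b$ such that $f(jZ_\eta)$ meets a given bounded subset of $G(L)/K$ is bounded.
It is therefore finite modulo the open subgroup $\J_\eta$.
Thus $f$ is quasi-compact, and so it is perfectly of finite type and universally bijective.
Such a morphism is finite over a dense open subset of the target.
There it is a universal homeomorphism of perfect schemes, and hence an isomorphism \cite[Lemma 3.8]{BS17}.
The largest open subset over which $f$ is an isomorphism is $\J_b$-stable, and its complement has smaller dimension.
Repeating the argument over the complement, we obtain the required partition.
\end{proof}

\begin{rema}
Each fiber of $Z_\eta\rightarrow D_\eta$ is embedded in $X_\mu(b)$ as a locally closed subscheme, because $P/H\cong PK/K$.
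So $Z_\eta\rightarrow X_\mu(b)$ is an immersion whenever $D_\eta$ is a point.
In general, Theorem \ref{main theo} shows that it is an immersion on a dense open subset of $Z_\eta$.
\end{rema}

\subsection{Irreducible Components and Cohomology}
The scheme $X_\mu(b)$ is equidimensional by \cite{HV12} and \cite{Takaya25}.
Let $\Lambda_\mu^{\mathrm{top}}(b)$ be the set of $\eta\in\Lambda_\mu(b)$ for which $\la\rho,\eta\ra$ is maximal.

\begin{coro}
\label{components}
The map $j\J_\eta\mapsto\overline{f(jZ_\eta)}$ is a bijection from $\bigsqcup_{\eta\in\Lambda^{\mathrm{top}}_\mu(b)}\J_b/\J_\eta$ to the set of irreducible components of $X_\mu(b)$.
The component $\overline{f(jZ_\eta)}$ is birational to $D_\eta\times\A^{\la\rho,\mu-u_\eta\eta\ra}$.
\end{coro}
\begin{proof}
By Theorem \ref{main theo}, the sets $f(jZ_\eta)$ form a locally finite partition of $X_\mu(b)$ into irreducible constructible subsets.
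So each component is the closure of exactly one of them.
By equidimensionality, the sets which occur in this way are those of maximal dimension.
The second statement holds because $f$ is an isomorphism over a dense open subset.
\end{proof}

The number of orbits and the fact that the stabilizers are parahoric were known (cf.\ \cite{ZZ20}, \cite{Nie22}).
The pieces of smaller dimension are needed in the next statement.
Fix a prime $\ell$ not dividing $q$, and write $H_c^*=\sum_i(-1)^i[H^i_c(-,\overline{\Q}_\ell)]$.
Then $H_c^*(D_\eta)$ is the Lusztig induction of the trivial character from the Levi subgroup of $\mathbf P_\eta$ to $\mathbf G_\eta^\phi$.

\begin{coro}
In the Grothendieck group of finitely generated smooth representations of $\J_b$, we have
$$H_c^*(X_\mu(b))=\sum_{\eta\in\Lambda_\mu(b)}\cInd_{\J_\eta}^{\J_b}H_c^*(D_\eta).$$
\end{coro}
\begin{proof}
Each member of the partition in Theorem \ref{main theo} is isomorphic to $\bigsqcup_\eta\J_b\times^{\J_\eta}Z'_\eta$ for some locally closed $Z'_\eta\subseteq Z_\eta$.
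So its cohomology is finitely generated.
By Bernstein's theorem, finitely generated smooth representations are closed under subquotients and extensions.
The excision sequences then show that the source and the target of $f$ have the same $H^*_c$.
Finally, $H_c^*(Z_\eta)=H_c^*(D_\eta)$ by Proposition \ref{bundle}.
\end{proof}

\section{Supersingular Loci}
\label{Shimura}
Let $p>2$.
Consider a Shimura variety of Hodge type whose level is hyperspecial at $p$ and sufficiently small away from $p$.
Let $\mathcal N$ be the perfection of its basic locus over $\overline{\F}_p$, and let $(G,\mu,b)$ be the associated local datum over $\Q_p$, with $b$ basic.
The uniformization theorem (\cite{RZ96}, \cite{Kim18}, combined with \cite[\S3]{Zhu17}) states that
$$\mathcal N\cong\bigsqcup_{i}\Gamma_i\backslash X_\mu(b)$$
for finitely many discrete, cocompact and torsion-free subgroups $\Gamma_i\subset\J_b$.
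Since $\nu_b$ is central, (\ref{conv}) gives $\Lambda_\mu(b)=\{\eta\in W_0\mu\mid\eta^\diamond\le\nu_b\}$.

\begin{theo}
\label{global}
There is a bijective morphism onto $\mathcal N$ from a finite disjoint union of copies of the $Z_\eta$ with $\eta\in\Lambda_\mu(b)$, in which $Z_\eta$ occurs $\sum_i|\Gamma_i\backslash\J_b/\J_\eta|$ times.
\begin{enumerate}[(i)]
\item For $\GSp_{2g}$, the set $\Lambda_\mu(b)$ is identified with the set of $\varepsilon\in\{\pm1\}^g$ such that $\varepsilon_1+\cdots+\varepsilon_j\le0$ for all $j$.
It has $\binom{g}{\lfloor g/2\rfloor}$ elements, and
$$\dim Z_\varepsilon=\sum_{\varepsilon_i=1}(g+1-i).$$
\item For $\GU(r,n-r)$ at an inert prime, the set $\Lambda_\mu(b)$ is identified with the set of $\eta\in\{0,1\}^n$ with $r$ entries equal to $1$ such that
$$\eta_1+\cdots+\eta_j\le\eta_n+\cdots+\eta_{n+1-j}\quad\text{for all } j\le\tfrac n2.$$
It has $\binom{\lfloor n/2\rfloor}{\lfloor r/2\rfloor}\binom{\lceil n/2\rceil}{\lceil r/2\rceil}$ elements, and $\dim Z_\eta=|\{i<j\mid\eta_i>\eta_j\}|$.
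\end{enumerate}
\end{theo}
\begin{proof}
Each $\Gamma_i$ acts freely on $\J_b/\J_\eta$ with finitely many orbits.
So the first statement follows from Theorem \ref{main theo}.

For the rest, we work modulo the center.
In (i), we have $\eta=\varepsilon/2$ and $\rho=(g,\ldots,1)$, and the fundamental weights are the partial sums of the coordinates.
The cardinality is a classical ballot number.

In (ii), we have $\sigma(\eta)_i=-\eta_{n+1-i}$, which gives the inequalities.
The dimension is given by (\ref{count}).
Let $n=2m$.
By the reflection principle, the number of solutions with $i\le r/2$ ones in the first half is $\binom mi\binom m{r-i}-\binom m{i-1}\binom m{r-i+1}$.
The sum over $i$ telescopes to $\binom m{\lfloor r/2\rfloor}\binom m{\lceil r/2\rceil}$.
If $n=2m+1$, the middle entry is unconstrained.
Adding the preceding numbers for $r$ and $r-1$, we get $\binom m{\lfloor r/2\rfloor}\binom{m+1}{\lceil r/2\rceil}$.
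\end{proof}

\begin{exam}
Let $g=3$.
There are three indices, of dimensions $0$, $1$ and $2$.
The last one is $\eta=\frac12(-1,1,-1)$.
For $u(x_1,x_2,x_3)=(x_2,-x_3,x_1)$, the vector
$$v_{u\vp^\eta}(t)=\frac{(t^2+t+1,\ t^2+t-1,\ -t^2+t+1)}{2(t^3+1)}$$
is dominant for $1<t\le\frac{1+\sqrt5}{2}$.
So $u_\eta=u$, $\lambda=\frac12(1,1,-1)$ and $z=(\frac34,\frac14,\frac14)$.
The affine roots vanishing at $z$ form a root system of type $A_2$, on which $\phi$ acts by an outer automorphism because $u^3=-1$.
Thus $Z_\eta$ is an $\A^1$-bundle over the Deligne-Lusztig curve of a unitary group in three variables, that is, over the Fermat curve of degree $p+1$ without its $\F_{p^2}$-points.
This agrees with the description of Li-Oort \cite{LO98}.
\end{exam}

\begin{exam}
For $\GU(2,3)$, the indices are $00011$, $00101$, $00110$, $01001$, $01010$ and $10001$, of dimensions $0,1,2,2,3,3$.
These are also the dimensions of the six non-empty Ekedahl-Oort strata of $X_\mu(b)$ found in \cite{Shimada24}.
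For $\GU(2,11)$ and $\GU(2,12)$, there are $42$ and $49$ indices respectively, which are the numbers of strata in the two diagrams displayed there.
\end{exam}

\end{document}
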